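\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Large Genus Asymptotics of GUE Correlators\\ with Arbitrary Valencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The joint cumulants of traces in the Gaussian Unitary Ensemble expand in
powers of the matrix size, with coefficients $a_g(\mu)$ that count ribbon
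graphs of genus $g$ whose valencies are the parts of a partition $\mu$.
We determine $a_g(\mu)$ up to a factor $1+O(1/g)$, with an absolute implied
constant and no hypothesis on $\mu$. The valencies may be odd or even and of
any size, and the numbers of vertices and faces are unrestricted. The main
term is a finite sum of non-negative terms, built from planar generating
functions and from one universal sequence. The order of the error is sharp.
As an application, we obtain a closed asymptotic formula, constant included,
for all even valency sequences when the genus and the number of faces are
proportional to the number of edges.
\end{abstract}

\section{Introduction}

Joint moments of traces are among the basic statistics of a random matrix.
For the Gaussian Unitary Ensemble (GUE), Jonnadula, Keating and Mezzadri
\cite{JKM} wrote them as sums of characters of the symmetric group. They used
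these sums to study how the corrections to the central limit theorem grow with
the order of the moment, and observed that cancellations make the resulting
bounds much too large. For the cumulants they turned to the topological
expansion. Its coefficients $a_g(\mu)$ count connected ribbon graphs, or maps,
of genus $g$ with valencies $\mu_1,\dots,\mu_l$. This expansion has no
cancellations, so a joint cumulant of any order is known, at any matrix size,
as accurately as these numbers are. Our purpose is to find $a_g(\mu)$ for
large $g$ without any restriction on $\mu$.

Fixed genus is a classical subject. Planar maps with prescribed valencies were
counted by Tutte \cite{Tutte} in the even case; for the general case see
Bouttier, Di Francesco and Guitter \cite{BDG}. Asymptotics on a fixed surface
go back to Bender and Canfield \cite{BC}, and were obtained under restrictions
on the valencies in \cite{Gao,Chapuy,BGH}. Dubrovin and Yang \cite{DY} gave
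exact generating series valid in every genus.

Much less is known when the genus grows. For maps with one vertex there is the
formula of Harer and Zagier \cite{HZ}. Their asymptotics were found by Angel,
Chapuy, Curien and Ray \cite{ACCR} when $g$ is proportional to the size, and by
Elvey Price, Fang, Louf and Wallner \cite{EFLW} in all regimes. Zhao
\cite{Zhao} studied GUE correlators that count maps with one face. Budzinski
and Louf \cite{BL1} estimated the number of triangulations of size $n$ and high
genus up to a factor $e^{o(n)}$. For bipartite maps with prescribed degrees
they proved ratio limits under a second moment condition on the degrees
\cite{BL2}. For the related intersection numbers of $\psi$-classes, uniform
large genus asymptotics are due to Aggarwal \cite{Agg} and to Guo, Yang and
Zagier \cite{GYZ}; see also \cite{EGGGL}. In the physics literature the growth
in $g$ is attributed to the tunnelling of a single eigenvalue. Mari\~no,
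Schiappa and Weiss \cite{MSW} derived from this a precise prediction for a
matrix model with a fixed potential.

Here we prove one formula that holds for all $\mu$, with relative error
$O(1/g)$. A single vertex of large valency, a trivalent graph and any mixture
of the two are covered by the same statement, and so is every number of faces.
Since the valencies are unbounded, there is no fixed potential to analyse. We
therefore keep the coupling constants as formal variables and prove every
estimate coefficient by coefficient.

Several ingredients of the proof are well known. We start from the matrix
formulation of orthogonal polynomials of Fokas, Its and Kitaev \cite{FIK}. We
compare it with the Gaussian case by a change of variables, as in
\cite{Shch,BFG}. The resulting recursion is a formal version of the expansion
used in \cite{DKMVZ,EM}. The principle that a product of factorially divergent
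series is governed by its extreme terms is that of Bender \cite{Bender}. The
new ingredient is a partial order in which this principle can be applied
uniformly in $\mu$.

The results are stated in Sec.~\ref{sec:results}, and
Sec.~\ref{sec:background} collects the standard facts we need. The
coefficientwise inequalities are established in Sec.~\ref{sec:ineq}. In
Sec.~\ref{sec:corr} we apply them to the correlators and prove the main
theorem. Sec.~\ref{sec:linear} evaluates the main term when the genus is
proportional to the number of edges, using a constant computed in
Appendix~\ref{app}.

\section{Statements and results}\label{sec:results}

Let $H$ be an $N\times N$ Hermitian matrix with density proportional to
$e^{-N\Tr H^2/2}$. For a non-empty partition $\mu=(\mu_1,\dots,\mu_l)$, the
joint cumulant of the traces has the expansion
\begin{equation}\label{eq:genus}
\E\Big[\prod_{i=1}^l\Tr H^{\mu_i}\Big]_c=\sum_{g\ge0}a_g(\mu)N^{2-2g-l}.
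\end{equation}
Here $a_g(\mu)$ is the number of ways of pairing the labelled half-edges at $l$
vertices of valencies $\mu_1,\dots,\mu_l$ into a connected ribbon graph of
genus $g$. Such a graph has $n=|\mu|/2$ edges and $f=n-l+2-2g$ faces. If $\mu$
has $m_k$ parts equal to $k$, we write $z_\mu=\prod_kk^{m_k}m_k!$ and
$t_\mu=\prod_kt_k^{m_k}$.

The main term is a coefficient in an algebra of functions of $y>2$. Put
\begin{equation}
q=(y^2-4)^{-1/2},\qquad D=-q\frac{d}{dy}.
\end{equation}
Let $\cA$ be the real algebra with basis the \emph{monomials} $q^a$ and $yq^a$,
$a\in\mathbb{Z}$. Products are reduced by $y^2=4+q^{-2}$. We denote by $[q]h$,
$[yq]h$, and so on, the coordinates of $h\in\cA$ in this basis. Define
\begin{equation}\label{eq:b}
b_1=q^3,\qquad b_{k+1}=Db_k-q^3\sum_{i+j=k}b_ib_j .
\end{equation}
Sums of this form always run over $i,j\ge1$. Thus $b_2=3yq^6$ and
$b_3=15q^7+71q^9$. With $U_j$ the Chebyshev polynomials of the second kind,
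let
\begin{equation}\label{eq:psi}
\psi_j=\frac{q^{-3}}{j^2-1}\,\frac{d}{dy}U_{j-1}(y/2)\quad(j\ge2),
\qquad \psi=\sum_{j\ge2}u_j\psi_j .
\end{equation}

We also need the generating functions of planar map enumeration \cite{BDG}.
These are the formal power series in $t_1,t_2,\dots$ determined by
\begin{equation}\label{eq:SR}
S=\sum_{k\ge1}t_k[z^0]\Big(z+S+\frac Rz\Big)^{k-1},\qquad
R=1+\sum_{k\ge1}t_k[z^{-1}]\Big(z+S+\frac Rz\Big)^{k-1}.
\end{equation}
Substitute in \eqref{eq:psi} the series
\begin{equation}\label{eq:u}
u_j=R^{(j+1)/2}\sum_{k\ge1}t_k[z^j]\Big(z+S+\frac Rz\Big)^{k-1},
\end{equation}
and define
\begin{equation}\label{eq:A}
A_g(\mu)=\frac{2z_\mu}{|\mu|}\,[t_\mu]\Big(R\,[q]+2S\sqrt R\,[yq]\Big)
\sum_{m\ge0}\frac{\psi^m}{m!}\,b_{2g-1+m}.
\end{equation}
We shall see that $b_k$, $\psi_j$, $S$, $\sqrt R$ and $u_j$ have non-negative
coefficients. Hence \eqref{eq:A} is a finite sum of non-negative terms.

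\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $g\ge1$ and every
non-empty partition $\mu$,
\begin{equation}
|a_g(\mu)-A_g(\mu)|\le\frac Cg\,A_g(\mu).
\end{equation}
\end{theorem}

The order of the error cannot be improved. For $\mu=(4g)$ only the leading
terms $b_k\sim(2k-1)!!\,y^{-2k-1}$ and $\psi_j\sim y^{j+1}/(j+1)$ at infinity
contribute, and $A_g(\mu)=(4g-1)!!/(2g)$. The exact value is
$a_g(\mu)=(4g-1)!!/(2g+1)$ \cite{HZ}.

Theorem~\ref{thm:main} follows by a change of basis from a simpler statement
about Chebyshev polynomials. Let $\tau_j(y)$ be a primitive of $2T_j(y/2)$,
where $T_j$ is the Chebyshev polynomial of the first kind. In this basis each
trace contributes a single factor.

\begin{theorem}\label{thm:cheb}
Let $r\in\{1,2\}$, $g\ge1$, $m\ge0$ and $j_1,\dots,j_m\ge2$. Then
\begin{equation}
[N^{1-2g-m}]\,\E\Big[\Tr H^r\prod_{i=1}^m\Tr\tau_{j_i}(H)\Big]_c
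=2\big(1+O(g^{-1})\big)\,[y^{2-r}q]\big(\psi_{j_1}\cdots\psi_{j_m}b_{2g-1+m}\big),
\end{equation}
with an absolute implied constant.
\end{theorem}

When all valencies are even, $S$ and $R$ can be eliminated. For
$\mu=(2k_1,\dots,2k_l)$ put
\begin{equation}
c_\mu=\prod_{i=1}^l\frac{(2k_i)!}{k_i!\,(k_i-1)!},\qquad
W_k=\binom{2k-1}{k}^{-1}\sum_{i=1}^{k-1}\binom{2k-1}{k+i}\psi_{2i+1},
\end{equation}
and for $I\subseteq\{1,\dots,l\}$ put $n_I=\sum_{i\in I}k_i$. Tutte's formula
\cite{Tutte} reads $a_0(\mu)=c_\mu(n-1)!/(n-l+2)!$. Its counterpart in large
genus is the following.

\begin{corollary}\label{cor:even}
Uniformly in $g\ge1$ and $\mu=(2k_1,\dots,2k_l)$,
\begin{equation}\label{eq:even}
a_g(\mu)=\big(1+O(g^{-1})\big)\,c_\mu\sum_{I\subseteq\{1,\dots,l\}}
\frac{(n-1)!\,(n_I+1)}{(n-l+|I|+1)!}\,
[q]\Big(b_{2g-1+|I|}\prod_{i\in I}W_{k_i}\Big).
\end{equation}
\end{corollary}

Next we evaluate this sum when $g$ and $f$ are of order $n$. Let
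\begin{equation}
s=y^2-4,\qquad \varphi=\int_2^y\sqrt{x^2-4}\,dx .
\end{equation}
For $s>0$ and $0<v<1/\varphi$ define
\begin{equation}\label{eq:Phi}
\begin{split}
\Phi(v,s)&=(2g-1)\log v+f\log(1-v\varphi)+\sum_{i=1}^l\log(1+vW_{k_i}),\\
\Lambda(v,s)&=1+\sum_{i=1}^l\frac{k_i\,vW_{k_i}}{1+vW_{k_i}} .
\end{split}
\end{equation}
Let $\Phi''$ be the Hessian matrix of $\Phi$ with respect to $(\log v,\log s)$.

\begin{theorem}\label{thm:linear}
Fix $\delta>0$. As $n\to\infty$, uniformly over all $\mu=(2k_1,\dots,2k_l)$ and
$g$ with $g\ge\delta n$ and $f\ge\delta n$,
\begin{equation}\label{eq:linear}
a_g(\mu)\sim c_\mu\,\frac{(n-1)!}{f!}\,
\frac{\sqrt s\,\Lambda\,e^{\Phi}}{2\pi\sqrt{-\det\Phi''}} .
\end{equation}
The right-hand side is evaluated at the point where $\min_s\max_v\Phi$ is
attained. This point is unique for large $n$.
\end{theorem}

No moment or tail condition is placed on the valencies. For $l=1$,
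\eqref{eq:linear} reduces to the formula of \cite{ACCR,EFLW}.

We note the limits of these results. For small $g$, Theorem~\ref{thm:main}
gives only an upper bound. We carry out the saddle point evaluation of
$A_g(\mu)$ only in the setting of Theorem~\ref{thm:linear}. Bipartite maps,
which belong to the Laguerre ensemble, are not treated.

\section{Background}\label{sec:background}

\subsection{Formal matrix integrals}

Let $V$ be a formal power series without constant term whose coefficients are
polynomials in $x$. For a polynomial function $F$ of $H$ set
\begin{equation}\label{eq:formal}
\langle F\rangle=\frac{\E[Fe^{N\Tr V(H)}]}{\E[e^{N\Tr V(H)}]}
=\sum_{m\ge0}\frac{N^m}{m!}\,\E\big[F\,(\Tr V(H))^m\big]_c .
\end{equation}
We write $\langle\,\cdot\,\rangle_t$ when $V=\sum_kt_kx^k/k$, and
$\langle\,\cdot\,\rangle_u$ when $V=\tau:=\sum_{j\ge2}u_j\tau_j$. Until
Sec.~\ref{sec:basis} the $u_j$ are independent formal variables. A vertex of
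valency two can be inserted into a ribbon graph in $|\mu|$ ways, so
\eqref{eq:genus} gives
\begin{equation}\label{eq:rooted}
[N^{1-2g}t_\mu]\,\langle\Tr H^2\rangle_t=|\mu|\,a_g(\mu)/z_\mu .
\end{equation}

\subsection{Chebyshev polynomials}

Write $y=z+z^{-1}$ with $z>1$, so that $q^{-1}=z-z^{-1}$. The polynomial
$\chi=U_{j-1}(y/2)=q(z^j-z^{-j})$ satisfies
$(y^2-4)\chi''+3y\chi'=(j^2-1)\chi$. Hence $\psi_j'=z^j-z^{-j}$, while
$\tau_j'=z^j+z^{-j}$. The constant in $\tau_j$ does not affect the cumulants,
and we choose it so that
\begin{equation}\label{eq:taupsi}
\tau_j-\psi_j=\frac{2z^{-j-1}}{j+1}-\frac{2z^{1-j}}{j-1}=O(1/y).
\end{equation}
The zeros of $\chi'$ lie in $(-2,2)$ and are symmetric about the origin. So
$\chi'$ is a positive multiple of a product of factors $q^{-2}+\lambda$ with
$\lambda>0$, and possibly of one factor $y$. Consequently
\begin{equation}\label{eq:psipos}
\text{$\psi_j$ is a positive combination of monomials $q^a$, $yq^a$ with $a$
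odd and $a\le-3$.}
\end{equation}

\subsection{Orthogonal polynomials}\label{sec:OP}

We use the matrices
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Fix $N$ and put $\hbar=1/N$. Let $p_m$ be the monic orthogonal polynomials for
the weight $\varpi(x)=e^{-Nx^2/2+N\tau(x)}$, and let $\mathsf h_m$ be their
squared norms. They exist as power series in $u$. Let $\mathsf h$ be the value
of $\mathsf h_{N-1}$ at $u=0$, let
$\tilde p_m(y)=\int_\R p_m(x)\varpi(x)(y-x)^{-1}dx$, and set
\begin{equation}
Y=\begin{pmatrix}p_N&\tilde p_N/\mathsf h\\
\mathsf h\,p_{N-1}/\mathsf h_{N-1}&\tilde p_{N-1}/\mathsf h_{N-1}\end{pmatrix},
\qquad Y_0=Y|_{u=0}.
\end{equation}
The following standard properties \cite{FIK} hold coefficientwise in $u$. The
matrix $Y$ is analytic off $\R$ and has determinant one. It equals
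$(I+O(1/y))y^{N\sigma_3}$ at infinity, and its boundary values satisfy
$Y_+=Y_-\left(\begin{smallmatrix}1&-2\pi i\varpi/\mathsf h\\0&1\end{smallmatrix}\right)$.
Moreover,
\begin{equation}\label{eq:resolvent}
(Y^{-1}Y')_{11}
=\int_\R\frac{p_N'(y)p_{N-1}(x)-p_{N-1}'(y)p_N(x)}{\mathsf h_{N-1}(y-x)}\,\varpi(x)\,dx
=\big\langle\Tr(y-H)^{-1}\big\rangle_u .
\end{equation}
Indeed, orthogonality allows us to replace $y$ by $x$ in the numerator, and the
Christoffel--Darboux formula then applies.

Two consequences of Liouville's theorem will be used. First,
$Ye^{N\tau\sigma_3/2}$ has the same jump as $Y_0$, so every $u$-coefficient of
\begin{equation}\label{eq:E1}
\cE_1=Ye^{N\tau\sigma_3/2}Y_0^{-1}
\end{equation}
is a polynomial in $y$. Second, $\Psi=Y_0e^{-Ny^2\sigma_3/4}$ has a constant
jump. At $u=0$ we have $\mathsf h_N=\mathsf h_{N-1}$, so that
$Y_0=(I+\sigma_1/y+\cdots)y^{N\sigma_3}$. Therefore
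\begin{equation}\label{eq:ODE}
\hbar\Psi'=\big(\Omega-\tfrac12y\sigma_3\big)\Psi .
\end{equation}
From now on we replace $Y$, $Y_0$ and the elements of $\cA$ by their expansions
in $\R((1/y))$.

Let $P=e^{\kappa\sigma_1}$, where $\kappa=\frac14\log\frac{y+2}{y-2}$. Then
$D\kappa=q^3$ and $P^2=q(yI+2\sigma_1)$. Since $\sigma_3$ and $\Omega$
anticommute with $\sigma_1$,
\begin{equation}\label{eq:conj}
P\sigma_3P^{-1}=q(y\sigma_3-2\Omega),\qquad P\Omega P^{-1}=q(y\Omega-2\sigma_3).
\end{equation}
Since $\varphi=y^2/2-1-2\log y+O(y^{-2})$, the matrix
\begin{equation}\label{eq:K}
K=P^{-1}\Psi e^{N(\varphi+1)\sigma_3/2}
\end{equation}
is a power series in $1/y$ with constant term $I$. By \eqref{eq:ODE} and
\eqref{eq:conj}, it satisfies
$\hbar(DK+q^3\sigma_1K)=\frac12(\sigma_3K-K\sigma_3)$. Hence $b=K_{12}/K_{22}$
obeys the Riccati equation $b=\hbar(Db+q^3-q^3b^2)$, and $c=K_{21}/K_{11}$
obeys the same equation with $-\hbar$ in place of $\hbar$. These equations have
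unique solutions in $y^{-1}\R[[1/y]]$. Comparing with \eqref{eq:b}, we obtain
\begin{equation}\label{eq:riccati}
b=\sum_{k\ge1}b_k\hbar^k,\quad c=\sum_{k\ge1}b_k(-\hbar)^k,\quad
D\log K_{11}=-q^3c,\quad D\log K_{22}=-q^3b .
\end{equation}

\section{Coefficientwise inequalities}\label{sec:ineq}

For $h,h'\in\cA$ we write $h\preceq h'$ if all coordinates of $h'-h$ are
non-negative. The element $|h|$ is obtained by taking the absolute value of
each coordinate. Since $y^2=4+q^{-2}$, we have $|hh'|\preceq|h||h'|$. The same
notation is applied to each coefficient of a power series and to each entry of
a matrix. We write $h\ll h'$ if $|h|\preceq Ch'$ with an absolute constant $C$.

\subsection{The sequence $b_k$}

We say that $q^a$ and $yq^a$ have \emph{degree} $a$. Their \emph{order} is
their order of vanishing at infinity, namely $a$ and $a-1$. Directly from the
definition of $D$,
\begin{equation}\label{eq:D}
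Dq^a=a\,yq^{a+3},\qquad D(yq^a)=4a\,q^{a+3}+(a-1)q^{a+1}.
\end{equation}
Thus $D$ raises degrees by at most $3$ and orders by at least $2$. It preserves
$\preceq$ on the span of the monomials of non-negative order.

Put $w=yq^3$. By \eqref{eq:D}, if $h\succeq0$ involves only monomials of order
at least $\nu\ge0$ and degree at most $d$, then $\nu wh\preceq Dh\preceq dwh$.
In particular, the elements $\beta_k=D^{k-1}q^3$ have orders at least $2k+1$
and degrees at most $3k$, and
\begin{equation}\label{eq:step}
(2k+1)\,w\beta_k\preceq\beta_{k+1}\preceq3k\,w\beta_k .
\end{equation}

\begin{lemma}\label{lem:beta}
For $k\ge2$,
\[
\sum_{i+j=k}\beta_i\beta_j\preceq8q^3\beta_{k-1},\qquad
q^6\beta_{k-1}\preceq\frac{\beta_{k+1}}{4(2k-1)(2k+1)} .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:step},
$\beta_i\beta_j\preceq\frac{3(i-1)}{2j+1}\beta_{i-1}\beta_{j+1}$ for $i\ge2$.
If $i\le j$, iteration gives
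\[
\beta_i\beta_j\preceq\prod_{m=1}^{i-1}\frac{3m}{2j+2m-1}\;\beta_1\beta_{k-1}
\preceq\Big(\frac34\Big)^{i-1}q^3\beta_{k-1}.
\]
Summation proves the first inequality. The second follows from
$4q^6\preceq w^2$ and \eqref{eq:step}.
\end{proof}

\begin{lemma}\label{lem:b}
For $k\ge1$ and $m\ge0$,
\[
\tfrac23\beta_k\preceq b_k\preceq\beta_k,\qquad
0\preceq D^mb_k-b_{k+m}\preceq\frac{\beta_{k+m}}{2k-1}.
\]
\end{lemma}

\begin{proof}
Let $e_k=Db_k-b_{k+1}=q^3\sum_{i+j=k}b_ib_j$. Then $e_1=0$ and
\begin{equation}\label{eq:telescope}
D^mb_k-b_{k+m}=\sum_{i=k}^{k+m-1}D^{k+m-1-i}e_i .
\end{equation}
If $0\preceq b_j\preceq\beta_j$ for all $j<i$, Lemma~\ref{lem:beta} gives
$0\preceq e_i\preceq\big(\frac1{2i-1}-\frac1{2i+1}\big)\beta_{i+1}$. These
factors sum to $1/3$ over $i\ge2$. The first claim therefore follows by
induction from \eqref{eq:telescope} with $k=1$. The second is then
\eqref{eq:telescope} for general $k$.
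\end{proof}

The next lemma shows that $y$ almost commutes with $D^m$. It is essential that
the loss does not depend on $m$.

\begin{lemma}\label{lem:commute}
Let $h\succeq0$ have degrees between $\nu\ge4$ and $d$. Then
$0\preceq D^m(yh)\preceq yD^mh$ for all $m\ge0$. The coefficients in these two
elements of any monomial of degree at least $d+3m-2r$ differ by a factor at
most $e^{2r/(\nu-3)}$.
\end{lemma}

\begin{proof}
We may assume that $h$ is a monomial of degree $a$. Multiplication by $y$ sends
$q^a$ to $yq^a$, and $yq^a$ to $4q^a+q^{a-2}$. Call the choice of the term
$q^{a-2}$ a \emph{drop}. By \eqref{eq:D}, $D$ acts as multiplication by $yq^3$
with an extra weight. This weight is the current degree, reduced by one if a
drop occurs.

Both $yD^mh$ and $D^m(yh)$ are thus sums over the same set of outcomes of $m+1$
successive multiplications by $y$, and only the extra weights differ. Let
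$\omega_i\in\{0,1\}$ indicate a drop at the $i$th multiplication, and put
\[
a_i=a+3(i-1)-2(\omega_1+\dots+\omega_{i-1})\ge\nu .
\]
The $i$th application of $D$ has weight $a_i-\omega_i$ in $yD^mh$, and weight
$a_i-2\omega_i-\omega_{i+1}$ in $D^m(yh)$. The ratio of these weights lies
between $1$ and $1+(\omega_i+\omega_{i+1})/(\nu-3)$. Finally, an outcome of
degree at least $d+3m-2r$ has at most $r$ drops.
\end{proof}

\subsection{Majorants}

For $h\in\cA$ define the power series in $u$
\begin{equation}\label{eq:hat}
\wh h=\sum_{m\ge0}\frac{\psi^m}{m!}D^mh .
\end{equation}
By Leibniz's rule, $h\mapsto\wh h$ is a ring homomorphism. By
\eqref{eq:psipos}, it preserves $\preceq$ on elements of non-negative order.
Set $\gamma_k=kq^3\beta_{k-1}$ for $k\ge2$, and
\begin{equation}
B_k=\wh\beta_k,\qquad G_1=\sum_{m\ge1}\frac{\psi^m}{m!}D^{m-1}q^6,\qquad
G_k=\wh\gamma_k\ \ (k\ge2),\qquad
\cM_k=\begin{pmatrix}G_k&B_k\\B_k&G_k\end{pmatrix}.
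\end{equation}

\begin{proposition}\label{prop:maj}
For all $k\ge1$,
\begin{gather}
\sum_{i+j=k}\cM_i\cM_j\ll\frac1k\cM_k,\label{eq:conv}\\
[yq]B_k\ll[q]G_k\ll[yq]B_k,\qquad [yq]G_k+[yq^3]G_k\ll[q]B_k .\label{eq:swap}
\end{gather}
\end{proposition}

\begin{proof}
We first treat the products in \eqref{eq:conv} that do not involve $G_1$. By
Lemma~\ref{lem:beta}, whenever the sums over $i+j=k$ are non-empty,
\[
\sum\beta_i\beta_j\preceq\frac8k\gamma_k,\qquad
\sum\beta_i\gamma_j\preceq8kq^6\beta_{k-2}\ll\frac{\beta_k}k,\qquad
\sum\gamma_i\gamma_j\preceq8k^2q^9\beta_{k-3}\ll\frac{\gamma_k}k .
\]
We then apply \eqref{eq:hat}. Next, $Dw\succeq q^6$ implies $G_1\preceq\wh w$.
Hence \eqref{eq:step} gives $G_1B_{k-1}\ll B_k/k$ for $k\ge2$, and
$G_1G_{k-1}\ll G_k/k$ for $k\ge3$. For the remaining product, regard $\psi$ as
an indeterminate. Then
\[
\partial_\psi G_1^2=2G_1\wh{q^6}\preceq2\wh{wq^6}=\tfrac13\partial_\psi\wh{q^6},
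\]
and integration gives $G_1^2\preceq G_2$. This proves \eqref{eq:conv}.

For any $h\in\cA$ we have $[yq](yh)=[q]h$ and $[q](yh)=4[yq]h+[yq^3]h$. To
prove \eqref{eq:swap}, it is therefore enough to show that the coefficients of
$q$ and of $yq$ in $yG_k$ agree with those in $B_k$ up to bounded factors.

Let $k\ge2$. All degrees in $\psi^m$ are at most $-3m$, so only the monomials
of degree at least $3m+1$ in $yD^m\gamma_k$ contribute to these coefficients.
Apply Lemma~\ref{lem:commute} with $\nu=2k+2$, $d=3k$ and $2r=3k-1$. It allows
us to replace $yD^m\gamma_k$ by $D^m(y\gamma_k)$ at the cost of a factor at
most $e^2$. By \eqref{eq:step}, $y\gamma_k\preceq\beta_k\preceq3y\gamma_k$, and
the claim follows. For $k=1$ the terms with $m=0$ do not contribute. For
$m\ge1$ we use $D^m\beta_1=3D^{m-1}(yq^6)$ and Lemma~\ref{lem:commute} with
$h=q^6$ and $r=1$.
\end{proof}

\section{Correlations}\label{sec:corr}

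We first solve a matrix factorisation problem in powers of an indeterminate
$\hbar$ and estimate its solution. We then show that this solution encodes
$\langle\Tr H\rangle_u$ and $\langle\Tr H^2\rangle_u$.

\subsection{A factorisation problem}

Let $\cG$ be the set of matrices
\begin{equation}\label{eq:G}
F=F^{(0)}I+F^{(1)}\sigma_1+F^{(2)}\Omega+F^{(3)}\sigma_3,\qquad F^{(i)}\in\cA,
\end{equation}
with $F^{(0)},F^{(1)}$ even in $q$ and $F^{(2)},F^{(3)}$ odd in $q$. It is an
algebra, being the fixed set of $q\mapsto-q$ composed with conjugation by
$\sigma_1$. We call a matrix $F$ \emph{regular} if the entries of $PFP^{-1}$
are polynomials in $y$.

Define a linear map $\cP:\cG\to\cG$ on the terms of \eqref{eq:G} as follows. It
keeps the monomials of positive order and deletes all the others, except that
\begin{equation}\label{eq:proj}
\cP(yq\,\sigma_3)=-2q\,\Omega,\qquad \cP(yq\,\Omega)=-2q\,\sigma_3 .
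\end{equation}
Then $\cP F=O(1/y)$, and $F-\cP F$ is regular. Indeed, a deleted even monomial
is a polynomial. A deleted odd monomial becomes a polynomial on multiplication
by $q$, which suffices by \eqref{eq:conj}. Finally, conjugation by $P$ takes
$yq\sigma_3+2q\Omega$ to $\sigma_3$, and $yq\Omega+2q\sigma_3$ to $\Omega$.

We apply $\cP$ to power series in $u$ coefficientwise. By \eqref{eq:swap},
\begin{equation}\label{eq:Pbound}
F\in\cG[[u]],\quad|F|\preceq\cM_k\quad\Longrightarrow\quad\cP F\ll\cM_k .
\end{equation}

For $k\ge1$ put
\[
X_k=b_k\begin{pmatrix}0&1\\(-1)^k&0\end{pmatrix},\qquad
\Theta_k=-\begin{pmatrix}(-1)^k&0\\0&1\end{pmatrix}
\sum_{m\ge1}\frac{\psi^m}{m!}D^{m-1}(q^3b_k).
\]
As a function of $q$, $b_k$ has the parity of $k$. Also $\psi$ is odd, and $D$
reverses parity. Hence $X_k$, $\wh X_k$ and $\Theta_k$ lie in $\cG[[u]]$.
Define
\begin{equation}\label{eq:J}
X=I+\sum_{k\ge1}X_k\hbar^k,\qquad
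\Delta=\exp\Big(\sum_{k\ge1}\Theta_k\hbar^k\Big),\qquad
\cJ=\wh X\Delta X^{-1}.
\end{equation}
A subscript $k$ on a series in $\hbar$ denotes the coefficient of $\hbar^k$.
Define the series $\rho$ and $Q$ by $\rho_0=Q_0=I$ and
\begin{equation}\label{eq:rec}
F_k=\cJ_k+\sum_{i+j=k}Q_i\cJ_j,\qquad \rho_k=\cP F_k,\qquad Q_k=\cP F_k-F_k
\qquad(k\ge1).
\end{equation}
By construction,
\begin{equation}\label{eq:fact}
\rho=Q\cJ,\qquad \rho=I+O(1/y),\qquad\text{$Q$ is regular},\qquad
\rho|_{u=0}=Q|_{u=0}=I .
\end{equation}

\begin{proposition}\label{prop:rho}
For all $k\ge1$ we have $\cJ_k,Q_k,\rho_k\ll\cM_k$, and
\begin{equation}\label{eq:rho}
\rho_k-\cP(\wh X_k-X_k)\ll\frac1k\cM_k .
\end{equation}
\end{proposition}

\begin{proof}
We use the same argument three times. Suppose that $Z_j\ll\cM_j$ for all $j$,
and that $|V_i|\preceq C_i\cM_i$ for $i<k$. Then \eqref{eq:conv} gives
\[
\sum_{i+j=k}|V_i||Z_j|\ll\frac1k\Big(\max_{i<k}C_i\Big)\cM_k .
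\]
Moreover, a sequence of non-negative numbers satisfying
$C_k\le C+(C/k)\max_{i<k}C_i$ is bounded in terms of $C$.

By Lemma~\ref{lem:b}, $X_k\ll\cM_k$ and $\wh X_k\ll\cM_k$. The recursion
\[
(X^{-1})_k=-X_k-\sum_{i+j=k}(X^{-1})_iX_j
\]
therefore gives first $(X^{-1})_k\ll\cM_k$, and then
$(X^{-1})_k+X_k\ll\cM_k/k$.

Next, $\Theta_k\ll\cM_k/k$. For $k=1$ this is the definition of $G_1$. For
$k\ge2$ it follows from $q^3b_k\preceq q^3\beta_k\preceq D\gamma_k/k$. The
recursion $\Delta_k=\Theta_k+\sum_{i+j=k}\frac jk\Delta_i\Theta_j$ gives first
$\Delta_k\ll\cM_k$, and then $\Delta_k\ll\cM_k/k$. Multiplying the three
factors of $\cJ$ and using \eqref{eq:conv}, we obtain
\[
\cJ_k-(\wh X_k-X_k)\ll\cM_k/k,\qquad \cJ_k\ll\cM_k .
\]

Finally, \eqref{eq:rec} and \eqref{eq:Pbound} give $Q_k\ll\cM_k$, and then
$F_k-\cJ_k\ll\cM_k/k$. One more application of \eqref{eq:Pbound} proves the
statements about $\rho_k$.
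\end{proof}

\subsection{Joint cumulants of Chebyshev polynomials}

\begin{proposition}\label{prop:exact}
Let $g\ge1$ and $k=2g-1$. In the notation \eqref{eq:G},
\begin{equation}\label{eq:exact}
[N^{-k}]\langle\Tr H\rangle_u=-[q]\rho_k^{(3)},\qquad
[N^{-k}]\langle\Tr H^2\rangle_u=2[q]\rho_k^{(2)}-2[yq^3]\rho_k^{(3)} .
\end{equation}
\end{proposition}

\begin{proof}
For a fixed monomial in $u$, the order of its coefficient in $\cM_k$ tends to
infinity with $k$. By Proposition~\ref{prop:rho} we may therefore put
$\hbar=1/N$ in \eqref{eq:fact}, and all series converge in $\R((1/y))[[u]]$. A
regular matrix of positive order vanishes, so $Q$ remains regular. By
\eqref{eq:riccati}, $K=X\operatorname{diag}(K_{11},K_{22})$ and
\begin{equation}\label{eq:JK}
\cJ=\wh KK^{-1}.
\end{equation}

\smallskip\noindent\textit{Change of variables.}
Since $D=-d/d\varphi$, Taylor's formula shows that
\[
\wh h=h(\zeta)=\sum_{m\ge0}\frac{(\zeta-y)^m}{m!}\frac{d^mh}{dy^m},
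\qquad\text{where }\zeta=\wh y,\quad\varphi(\zeta)=\varphi(y)-\psi .
\]
This is an identity between differential operators, so it applies to formal
series as well. For $m\ge1$, the elements $\psi^mD^my=-\psi^mD^{m-1}q$ and
$\psi^mD^m\kappa=\psi^m\beta_m$ are even in $q$ and have degrees at most $0$.
They are therefore polynomials in $y$. Hence $\zeta$ and $\wh\kappa-\kappa$
have polynomial coefficients. So do
\[
\cE_2=\wh\Psi\Psi^{-1}\qquad\text{and}\qquad
\cE_3=\wh PP^{-1}=e^{(\wh\kappa-\kappa)\sigma_1},
\]
because by \eqref{eq:ODE} every derivative of $\Psi$ is a polynomial matrix
times $\Psi$. Both matrices equal $I$ at $u=0$. From \eqref{eq:K} and
\eqref{eq:JK},
\begin{equation}\label{eq:transport}
\cE_3P\cJ P^{-1}=\wh\Psi e^{-N\psi\sigma_3/2}\Psi^{-1}
=\cE_2Y_0e^{-N\psi\sigma_3/2}Y_0^{-1}.
\end{equation}

\smallskip\noindent\textit{Identification of $\rho$.}
Let $\tilde\rho=P^{-1}Ye^{N(\tau-\psi)\sigma_3/2}Y_0^{-1}P$. By
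\eqref{eq:taupsi}, $\tilde\rho=I+O(1/y)$. By \eqref{eq:E1} and
\eqref{eq:transport}, $\tilde\rho=\tilde Q\cJ$, where
$\tilde Q=P^{-1}\cE_1\cE_2^{-1}\cE_3P$ is regular. Thus
$\tilde\rho\rho^{-1}=\tilde QQ^{-1}$ is regular and equals $I+O(1/y)$, so it is
$I$. We conclude that $\rho=\tilde\rho$. In particular, $\det\rho=1$.

\smallskip\noindent\textit{The moments.}
Substitute $Y=P\rho P^{-1}Y_0e^{-N(\tau-\psi)\sigma_3/2}$ in
\eqref{eq:resolvent}. Since $P^{-1}P'=-q^2\sigma_1$, and $P^{-1}Y_0$ is $X$
times a diagonal matrix,
\begin{equation}\label{eq:W}
\big\langle\Tr(y-H)^{-1}\big\rangle_u
=\E\Tr(y-H)^{-1}-\tfrac N2(\tau-\psi)'+(X^{-1}\Xi X)_{11},
\end{equation}
where $\Xi=\rho^{-1}\rho'-q^2(\rho^{-1}\sigma_1\rho-\sigma_1)$. We have
$\Xi=O(y^{-2})$ and $X=I+O(y^{-3})$, so the last term is
$\Xi_{11}+O(y^{-5})$.

Write $\rho=I+\mathsf a/y+\mathsf b/y^2+\cdots$. From $\det\rho=1$ we get
$\Tr\mathsf a=0$ and $\mathsf a^2=(\Tr\mathsf b)I$. Hence
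\begin{align*}
[y^{-2}]\Xi_{11}&=-\mathsf a_{11}=-[y^{-1}]\rho^{(3)},\\
[y^{-3}]\Xi_{11}&=(\mathsf a^2-2\mathsf b)_{11}+\mathsf a_{12}-\mathsf a_{21}
=2[y^{-1}]\rho^{(2)}-2[y^{-2}]\rho^{(3)} .
\end{align*}
The odd monomials of positive order are $q=y^{-1}+O(y^{-3})$,
$yq^3=y^{-2}+O(y^{-4})$, and monomials of order at least $3$. Since
$\E\Tr H=0$ and $\E\Tr H^2=N$, the first two terms on the right of
\eqref{eq:W} contribute to these two moments only at order $N^1$. The identity
\eqref{eq:W} holds for every $N$, and each $u$-coefficient of the moments is a
Laurent polynomial in $N$ on both sides. Comparing the coefficients of $N^{-k}$
gives \eqref{eq:exact}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:cheb}]
Let $k=2g-1$, so that $\wh X_k-X_k=(\wh b_k-b_k)\Omega$. Note that
$[q]b_k=[yq]b_k=0$. Insert \eqref{eq:rho} in \eqref{eq:exact}, and use
\eqref{eq:proj} and \eqref{eq:swap}. This gives
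\begin{align*}
[N^{-k}]\langle\Tr H\rangle_u-2[yq]\wh b_k
&\ll\tfrac1k[q]G_k\ll\tfrac1k[yq]B_k,\\
[N^{-k}]\langle\Tr H^2\rangle_u-2[q]\wh b_k
&\ll\tfrac1k\big([q]B_k+[yq^3]G_k\big)\ll\tfrac1k[q]B_k .
\end{align*}
Let $L_g=\sum_{m\ge0}\psi^mb_{k+m}/m!$. By Lemma~\ref{lem:b},
$\wh b_k-L_g\ll B_k/k$ and $B_k\ll L_g$. Therefore
\begin{equation}\label{eq:core}
[N^{1-2g}]\langle\Tr H^r\rangle_u-2[y^{2-r}q]L_g\ll\frac1g\,[y^{2-r}q]L_g,
\qquad r=1,2 .
\end{equation}
By \eqref{eq:formal}, the theorem is the coefficient of
$u_{j_1}\cdots u_{j_m}$ in \eqref{eq:core}.
\end{proof}

\subsection{Change of basis}\label{sec:basis}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Let $d_j=\sum_kt_k[z^j](z+S+R/z)^{k-1}$. The substitution $z\mapsto R/z$ shows
that $d_{-j}=R^jd_j$. By \eqref{eq:SR}, the series $S$, $R$ and $d_j$ have
non-negative coefficients, and $R=1+Rd_1$. Hence $\sqrt R=(1-d_1)^{-1/2}$ and
the series $u_j$ in \eqref{eq:u} have non-negative coefficients too.

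Let $\mathcal V(x)=x^2/2-\sum_kt_kx^k/k$ and $y=z+z^{-1}$. Then
\begin{align*}
\frac d{dy}\mathcal V(S+\sqrt R\,y)
&=\sqrt R\,S+R(z+z^{-1})-\sum_{j\in\mathbb Z}R^{(j+1)/2}d_jz^j\\
&=y-\sum_{j\ge2}u_j(z^j+z^{-j}).
\end{align*}
So $\mathcal V(S+\sqrt R\,y)=y^2/2-\tau(y)$ up to a constant. The substitution
$H\mapsto S+\sqrt R\,H$ is the identity at $t=0$, and may therefore be made in
the formal Gaussian integrals \eqref{eq:formal}. It gives
\[
\langle\Tr H^2\rangle_t
=NS^2+2S\sqrt R\,\langle\Tr H\rangle_u+R\,\langle\Tr H^2\rangle_u .
\]
The inequality \eqref{eq:core} is preserved, with the same constant, when
series with non-negative coefficients are substituted for the $u_j$. It is also
preserved under multiplication by $R$ or $2S\sqrt R$. Taking the coefficient of
$t_\mu$ and using \eqref{eq:rooted} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
Set $t_k=0$ for odd $k$, and put $x_k=\binom{2k-1}kt_{2k}$. Then $S=0$,
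$R=1+\sum_kx_kR^k$ and $\psi=\sum_kx_kR^kW_k$. Give each of the $l$ parts of
$\mu$ its own variable $x$, and extract the coefficient of the product of these
variables. This absorbs the factorials in $z_\mu$, and the remaining constants
in \eqref{eq:A} combine to $c_\mu/n$.

By Lagrange inversion, the product of the variables indexed by a set $J$ has
coefficient $a(a+n_J-1)!/(a+n_J-|J|)!$ in $R^a$. Let $I$ be the set of parts
whose variables are taken from the explicit factors $x_k$ in $\psi^m$. The
remaining variables come from $R^{n_I+1}$, with coefficient
$(n_I+1)\,n!/(n-l+|I|+1)!$. Summing over $I$ gives \eqref{eq:even}.
\end{proof}

\section{Genus proportional to the number of edges}\label{sec:linear}

We need the values of $b_m$ at real points. The following lemma is proved in
Appendix~\ref{app}.

\begin{lemma}\label{lem:real}
As $m\to\infty$, locally uniformly in $y>2$,
\[
b_m(y)\sim\frac{(m-1)!}{2\pi\,\varphi(y)^m}.
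\]
\end{lemma}

\begin{proof}[Proof of Thm.~\ref{thm:linear}]
Define
\[
Z(s)=q^{-1}\sum_I\frac{n_I+1}{(n-l+|I|+1)!}\,
\big(D^{g+|I|}b_{g-1}\big)\prod_{i\in I}W_{k_i}.
\]
Counting the parities in $y$ and in $q$ shows that $Z$ is a Laurent polynomial
in $s=q^{-2}$. Its coefficients are non-negative. By Corollary~\ref{cor:even}
and Lemma~\ref{lem:b},
\begin{equation}\label{eq:aZ}
a_g(\mu)\sim c_\mu(n-1)!\,[s^0]Z .
\end{equation}
Let $\xi_s$ be the random integer equal to $r$ with probability
$s^r([s^r]Z)/Z(s)$. We prove a local limit theorem for $\xi_s$. Constants may
now depend on $\delta$. In steps (1) and (2) they may also depend on a compact
subset of $(0,\infty)$ to which $s$ is confined.

\smallskip\noindent(1) \textit{The characteristic function.}
Since $yq^a=Dq^{a-3}/(a-3)$, each $D^{g+|I|}b_{g-1}$ is a positive combination
of elements $D^mq^a$ with $a\ge1$ and $m\ge g$. Such an element is $q^{a+3m}$
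times an even or odd polynomial of degree $m$ in $y$. On the imaginary axis it
is a constant times a real function that vanishes at both ends. By Rolle's
theorem and induction on $m$, all $m$ zeros of the polynomial lie on this axis.
Thus $D^mq^a$ is a positive multiple of a monomial times
$\prod_{i\le m/2}(s+\lambda_i)$, with $\lambda_i\ge4$. The two extreme
coefficients can be read from \eqref{eq:D}, and they give
\[
\prod_{i\le m/2}\frac{\lambda_i}4=\prod_{i=0}^{m-1}\frac{a+3i}{a+2i}
\le\Big(\frac32\Big)^m .
\]
For large $g$, at least $g/5$ of the $\lambda_i$ therefore lie in $[4,21]$.
Hence $\xi_s$ is a mixture of variables, each of which has at least $g/5$
independent Bernoulli summands with parameters bounded away from $0$ and $1$.
It follows that, for some $c_1>0$,
\begin{equation}\label{eq:char}
\operatorname{Var}\xi_s\ge c_1n,\qquad
|\E e^{i\theta\xi_s}|\le e^{-c_1n\theta^2}\quad(|\theta|\le\pi).
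\end{equation}

\smallskip\noindent(2) \textit{Real values of $Z$.}
Since $2g-1+f=n-l+1$, the beta integral gives
\[
\frac{(2g-2+m)!}{(n-l+m+1)!}\,\varphi^{-(2g-1+m)}
=\frac1{f!}\int_0^{1/\varphi}v^{2g-2+m}(1-v\varphi)^f\,dv .
\]
Use Lemmas~\ref{lem:b} and~\ref{lem:real} in each term of $Z$ and sum over $I$.
We obtain
\begin{equation}\label{eq:Zint}
Z(s)\sim\frac{\sqrt s}{2\pi f!}\int_0^{1/\varphi}\Lambda\,e^{\Phi}\,\frac{dv}v .
\end{equation}
We have $v^2\partial_v^2\Phi\le-(2g-1)$, so $\Phi$ has a unique maximum in $v$.
At the maximum, $v\varphi/(1-v\varphi)$ lies between $(2g-1)/f$ and
$(2g-1+l)/f$. Hence $v\varphi$ is bounded away from $0$ and $1$ there.

Next we bound the derivatives of $\Phi$. From $\psi_j'=z^j-z^{-j}$ we get
$\binom{2k-1}kW_k'=y^{2k-1}+O(4^k)$. Integrating from $y=2$ gives
\[
\binom{2k-1}kW_k=\frac{y^{2k}}{2k}+O(4^k),
\]
also for complex $y$ near the real values considered. In particular, $W_k$
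grows exponentially with $k$. Consequently $\log(1+vW_k)$ is analytic and
$O(k)$ on a complex neighbourhood of the relevant points $(v,s)$ that does not
depend on $k$. So all derivatives of $\Phi$ of bounded order are $O(n)$ there.
Likewise the logarithmic derivatives of $vW_k/(1+vW_k)$ are bounded uniformly
in $k\ge2$, and hence so are those of $\Lambda$. Everywhere,
$1\le\Lambda\le n+1$.

Laplace's method therefore applies uniformly to \eqref{eq:Zint}. Write
$s=e^\eta$ and $\Phi_*(\eta)=\max_v\Phi$. Then
\begin{equation}\label{eq:Zreal}
Z(e^\eta)\sim\frac{\sqrt s\,\Lambda}{2\pi f!}
\sqrt{\frac{2\pi}{-(v\partial_v)^2\Phi}}\;e^{\Phi_*(\eta)},
\end{equation}
where the prefactor is evaluated at the maximum. The logarithm of the prefactor
has bounded derivative in $\eta$, and the derivatives of $\Phi_*$ are $O(n)$.
By \eqref{eq:char}, the second derivative of $\log Z(e^\eta)$ is at least
$c_1n$. Taking second differences of the logarithm of \eqref{eq:Zreal} with a
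small fixed step, we deduce that $\Phi_*''\ge c_1n/2$ for large $n$.

\smallskip\noindent(3) \textit{The saddle point.}
Clearly $\Phi_*(0)\le Cn$. For a lower bound take $v=1/(2\varphi)$. If $s\le1$,
then $\varphi\le Cs$, and so $\Phi_*(\eta)\ge(2g-1)|\eta|-Cn$. If $s\ge1$, then
again $\varphi\le Cs$, and the leading term of $W_k$ gives $W_k\ge C^{-k}s^k$
for $k\ge2$. Hence $\Phi_*(\eta)\ge(f-1)\eta-Cn$. The minimum of $\Phi_*$ is
thus attained in a compact interval depending only on $\delta$. By step (2), it
is attained at a unique point $\eta_*$ when $n$ is large.

\smallskip\noindent(4) \textit{The local limit.}
Put $s=e^{\eta_*}$ and $\Sigma^2=\Phi_*''(\eta_*)$, which is of order $n$. For
fixed real $x$, \eqref{eq:Zreal} gives
\[
\E e^{x\xi_s/\Sigma}=Z(e^{\eta_*+x/\Sigma})/Z(e^{\eta_*})\longrightarrow e^{x^2/2}.
\]
So $\xi_s/\Sigma$ tends in law to a standard normal variable along any sequence
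of admissible $(\mu,g)$. Fourier inversion and dominated convergence, justified
by \eqref{eq:char}, give $[s^0]Z\sim Z(s)/(\sqrt{2\pi}\,\Sigma)$. Finally,
$\Sigma^2\,(v\partial_v)^2\Phi=\det\Phi''$. Combining this with \eqref{eq:aZ}
and \eqref{eq:Zreal} proves \eqref{eq:linear}.
\end{proof}

\appendix
\section{The sequence $b_k$ at real points}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:real}]
Regard $b_k$ as a function of $\varphi\in(0,\infty)$. Since $D=-d/d\varphi$ and
$D^mb_k\succeq0$, it is completely monotone. By Bernstein's theorem it extends
analytically to $\operatorname{Re}\varphi>0$. Near $y=2$ the function
$\varphi^{2/3}$ is a local coordinate, and $q^3\sim1/(6\varphi)$. The degrees
in $b_k$ are at most $3k$ and have the parity of $k$. Hence $\varphi^kb_k$ is
an analytic function of $\varphi^{2/3}$ near $0$. Let $x_k$ be its value at
$0$.

The Taylor series of $b_k$ about a positive value of $\varphi$ thus has the
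origin as its only singularity on the circle of convergence. Singularity
analysis \cite{FO} gives, for fixed $k$ and locally uniformly in $\varphi$,
\[
D^{m-k}b_k\sim\frac{x_k}{(k-1)!}\,\frac{(m-1)!}{\varphi^m}\qquad(m\to\infty).
\]
By Lemma~\ref{lem:b}, $b_m=(1+O(1/k))D^{m-k}b_k$ for $m\ge k$ and $y>2$. It
remains to show that $x_k/(k-1)!\to1/(2\pi)$.

By \eqref{eq:b}, the formal series $x(\omega)=\sum_kx_k\omega^k$ satisfies
$x=\omega^2x'+\omega(1-x^2)/6$. Define $d(\omega)=\sum_kd_k\omega^k$ by $d_0=1$
and $6\omega d'=-xd$, and put $\alpha=xd=\sum_k\alpha_k\omega^k$. Then
$\alpha=\omega^2\alpha'+\omega d/6$. Hence, for $k\ge1$,
\[
d_k=-\frac{\alpha_k}{6k},\qquad\alpha_1=\frac16,\qquad
\alpha_{k+1}=k\Big(1-\frac1{36k^2}\Big)\alpha_k .
\]
Euler's product for the sine gives
\[
\frac{\alpha_k}{(k-1)!}\longrightarrow\frac16\cdot\frac{\sin(\pi/6)}{\pi/6}
=\frac1{2\pi}.
\]
By Lemma~\ref{lem:b}, $0\le x_i\le(i-1)!$, and clearly $|d_j|\le(j-1)!$.
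Therefore $\alpha_k-x_k=\sum_{i+j=k}x_id_j=O((k-2)!)$, which completes the
proof.
\end{proof}

\end{document}
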